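# Minimizing $\frac n2$-harmonic maps in every homotopy class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $n\ge3$ every homotopy class of maps from $\mathbb S^n$ into a sphere, of any dimension and any shape, contains a smooth minimizer of the conformally invariant energy $\int|\Delta^{n/4}u|^2$. Minimizing sequences are compact up to Möbius transformations. The same holds for simply connected irreducible symmetric targets. For these targets the Dirichlet problem with non-constant boundary values also has a minimizer in every topological class. Both the compactness and the result on the Dirichlet problem are false for $n=2$. The proof rests on an energy expansion showing that, for $n\ge3$, two bubbles attract each other once one of them is suitably rotated.

**Contents.** 1. Introduction. 2. Sobolev Spaces, Möbius Group and Homotopy Classes. 3. Splitting of Bounded Sequences. 4. Euler–Lagrange Equations. 5. Interaction Estimates. 6. Optimal Decompositions. 7. The Dirichlet Problem. 8. Degree One and a Counterexample. A. Ingredients for Higher Regularity.

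## 1 Introduction

J. Sacks and K. Uhlenbeck [SU] described what happens when the Dirichlet energy is minimized in a homotopy class of maps from $\mathbb S^2$ into a closed simply connected manifold $N$. Since the energy is conformally invariant, a minimizing sequence can break into several bubbles. One obtains minimizers only for a set of classes generating $\pi_2(N)$, and this restriction is real [Fu]. It persists for the Dirichlet problem with values in $\mathbb S^2$. There H. Brezis and J.-M. Coron [BC] and J. Jost [Jo] found minimizers in two classes, but for some boundary values no other class contains one [BC], [Ku].

The picture of generating sets extends to the energy $\int|\nabla u|^n$ in dimension $n$, by F. Duzaar and E. Kuwert [DK], and to the $W^{s,n/s}$-energies, by K. Mazowiecka and A. Schikorra [MS]. See [MMS1], [MMS2] for recent existence results. Again not every class is attained: for $n\ge3$, Liouville's theorem rules out minimizers of the $n$-energy of degree two from $\mathbb S^n$ to itself.

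We study the quadratic conformally invariant energy in dimension $n$,
$$
E(u)=\int_{\mathbb R^n}|\Delta^{\frac n4}u|^2 ,\qquad u:\mathbb R^n\cup\{\infty\}=\mathbb S^n\to N\subset\mathbb R^L .
$$
The regularity of its critical points is well understood. It is due to F. Hélein [Hé] for $n=2$ and to F. Da Lio and T. Rivière [DR] for $n=1$. A. Schikorra [S1] treated round spheres in all dimensions, and general targets are covered by [GS], [DL], [S2].

Much less is known about which critical points exist when $n\ge3$. For $n=4$ the energy was studied by X. Xu and P. Yang [XY]. G. Angelsberg [An] found a homotopically nontrivial critical point with values in $\mathbb S^4$, as well as minimizers in two classes for certain Dirichlet data. For even $n$, minimizing sequences were analysed by A. Gastel and A. Nerf [GN]. To our knowledge it was open even whether there is a minimizer of degree two from $\mathbb S^4$ to $\mathbb S^4$.

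Throughout, $N\subset\mathbb R^L$ is a smooth, closed, simply connected submanifold, and $\pi(y)$ is the orthogonal projection onto $T_yN$. We write $\mathcal H=H^{n/2}(\mathbb S^n,\mathbb R^L)$, and $\mathcal H(N)$ for its $N$-valued elements. The bilinear form of $E$ is denoted by $\langle\cdot,\cdot\rangle$. Every $u\in\mathcal H(N)$ has a homotopy class $[u]\in\pi_n(N)$, see Section 2.2, and we set
$$
e(\alpha)=\inf\{E(u):u\in\mathcal H(N),\ [u]=\alpha\}.
$$

**Definition 1.1.** A map $u\in\mathcal H(N)$ is *$\frac n2$-harmonic* in an open set $D\subset\mathbb S^n$ if $\langle u,\pi(u)\varphi\rangle=0$ for every $\varphi\in\mathcal H\cap L^\infty$ with compact support in $D$.

We consider two kinds of targets.

* **(A)** $N$ is homeomorphic to $\mathbb S^k$ for some $k\ge2$.
* **(B)** A connected Lie group of isometries of $\mathbb R^L$ preserves $N$ and acts transitively on it, and the stabilizer of a point acts irreducibly on the tangent space.

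No symmetry or curvature is assumed in (A). Condition (B) covers all simply connected irreducible symmetric spaces of compact type, equivariantly embedded. Examples are $\mathbb{CP}^k$, complex Grassmannians and $SU(k)$.

**Theorem 1.2.** *Let $n\ge3$ and let $N$ satisfy (A) or (B).*

1. *Every class $\alpha\in\pi_n(N)$ contains a smooth map $u$ with $E(u)=e(\alpha)$.*
2. *If $\alpha,\beta\neq0$, then $e(\alpha+\beta)<e(\alpha)+e(\beta)$.*
3. *Every minimizing sequence in a class $\alpha\ne0$ has a subsequence which, after composition with Möbius transformations of $\mathbb S^n$, converges strongly in $\mathcal H$ to a minimizer.*

So for $n\ge3$ every element of every group $\pi_n(\mathbb S^k)$, $k\ge 2$, has a smooth $\frac n2$-harmonic representative. In particular, there are biharmonic maps $\mathbb R^4\to\mathbb S^4$ of finite energy and any degree. For $n=1,2$ and the round target $\mathbb S^n$, assertions 2 and 3 fail, because Blaschke products and rational maps give $e(d)=|d|\,e(1)$.

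**Theorem 1.3 (Dirichlet Problem).** *Let $n\ge3$ and let $N$ satisfy (A) or (B). Let $D\subset\mathbb R^n$ be a smoothly bounded domain, and let $g\in\mathcal H(N)$ have non-constant trace on $\partial D$. Then for every $\alpha\in\pi_n(N)$ the energy attains its minimum on*
$$
\{u\in\mathcal H(N):\ u=g\text{ a.e. outside }D,\ [u]=\alpha\}.
$$
*The minimizers are smooth and $\frac n2$-harmonic in $D$. In particular, if $\pi_n(N)$ is infinite, the Dirichlet problem has infinitely many solutions.*

For arbitrary targets we obtain a geometric obstruction to bubbling. We say that smooth maps $u,v$ *interact* if there are points $p,q$ with $u(p)=v(q)$ such that the images of $du_p$ and $dv_q$ are not orthogonal.

**Theorem 1.4 (Arbitrary Targets).** *Let $n\ge3$.*

1. *The function $e$ is subadditive. Every $\alpha\neq0$ can be written as $[v_1]+\dots+[v_J]$, where the $v_j$ are smooth minimizers of nonzero classes and $\sum_jE(v_j)=e(\alpha)$.*
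2. *In any such decomposition, $v_i$ and $v_j$ do not interact for $i\ne j$.*
3. *There is a target $N$ with a class that contains no minimizer.*

The first assertion is of the familiar Sacks–Uhlenbeck type. The second is the new point, and the third shows that Theorem 1.2 needs some hypothesis on $N$.

Our main tool is the following expansion, in which $\iota(x)=x/|x|^2$.

**Theorem 1.5 (Interaction Estimate).** *Let $n\ge3$. Let $u\in\mathcal H(N)$ be smooth near $\overline{B_\rho(0)}$, and let $v\in C^\infty(\mathbb S^n,N)$ satisfy $v(\infty)=u(0)$. For small $\varepsilon>0$ there are maps $w_\varepsilon\in\mathcal H(N)$, smooth in $B_\rho(0)$ and equal to $u$ outside a compact subset of it, such that*
$$
w_\varepsilon(0)=v(0),\qquad[w_\varepsilon]=[u]+[v],\qquad \lim_{\varepsilon\to0}E(w_\varepsilon)=E(u)+E(v).
$$
*If $u$ is $\frac n2$-harmonic in $B_\rho(0)$ and $v$ is $\frac n2$-harmonic in $\mathbb S^n$, then with $A=\nabla u(0)$ and $B=\nabla(v\circ\iota)(0)$,*
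$$
E(w_\varepsilon)=E(u)+E(v)-(n-1)!\,|\mathbb S^n|\operatorname{tr}(B^TA)\,\varepsilon+o(\varepsilon).\tag{1.1}
$$

The role of the dimension can be read off from (1.1). Rotating $v$ by $R\in SO(n)$ turns the trace into $\operatorname{tr}(R^TB^TA)$. For $n=2$ this can vanish for every $R$ although $B^TA\neq0$, as it does for two holomorphic maps. For $n\ge3$ it can be made positive whenever $B^TA\neq0$. Conformal invariance lets us choose the two gluing points freely, and Sard's theorem or the symmetry of $N$ supplies points where $B^TA\ne0$.

Lowering an energy by gluing in a suitably rotated bubble is an idea from [BC], from C. Taubes' work on Yang–Mills fields [Ta], and from the Skyrme model [MSS]. Closest in spirit is the connected sum inequality of M. Bauer and E. Kuwert for Willmore surfaces [BK]. To follow homotopy classes along minimizing sequences we use extensions to hyperbolic space, as J. Van Schaftingen does in [VS]. This avoids cutting maps that are not continuous.

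Sections 2 to 4 contain the compactness and regularity tools. Theorem 1.5 is proved in Section 5, and the other theorems are proved in Sections 6 to 8.

*Notation.* We set $P=(-\Delta)^{n/2}$, and $\Delta^{n/4}$ stands for $(-\Delta)^{n/4}$. The mean of $f$ over $\mathbb S^n$ is $\bar f$. We write $a\lesssim b$ for $a\le Cb$, where $C$ does not depend on the small parameters or on the point considered. From now on $n\geq3$.

## 2 Sobolev Spaces, Möbius Group and Homotopy Classes

### 2.1 Conformal Invariance

We recall some standard facts, see [Be], [CY]. Let $\mathcal P$ be the operator on $\mathbb S^n$ which multiplies spherical harmonics of degree $\ell$ by $\ell(\ell+1)\cdots(\ell+n-1)$. In stereographic coordinates, for $f\in C^\infty(\mathbb S^n)$ and $g\in\mathcal H$,
$$
Pf=\Big(\frac2{1+|x|^2}\Big)^n\mathcal Pf,\qquad \langle f,g\rangle=\int_{\mathbb R^n}Pf\cdot g=\int_{\mathbb S^n}\mathcal Pf\cdot g .\tag{2.1}
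$$
The form $\langle\cdot,\cdot\rangle$ is invariant under all Möbius transformations, including $\iota$. The spectrum of $\mathcal P$ gives
$$
E(f)\ge n!\int_{\mathbb S^n}|f-\bar f|^2 ,\tag{2.2}
$$
with equality only for restrictions of affine maps. Moreover, $E(f)+|\bar f|^2$ is equivalent to $\|f\|^2_{\mathcal H}$. For $f\in C^\infty(\mathbb S^n)$,
$$
f(x)=\text{const}+\frac1{c_n}\int_{\mathbb R^n}\log\frac1{|x-y|}\,Pf(y)\,dy,\qquad c_n=\tfrac12(n-1)!\,|\mathbb S^n| .\tag{2.3}
$$
Off the diagonal, the kernel of $P$ is a multiple of $|x-y|^{-2n}$. Hence, for bounded $f$, the distribution $Pf$ is smooth on every open set on which $f$ is smooth.

For $s>0$ and smooth $F$ with $F(0)=0$ we have the product and composition estimates [RS]
$$
\|fg\|_{H^s}\lesssim\|f\|_\infty\|g\|_{H^s}+\|g\|_\infty\|f\|_{H^s},\qquad\|F(f)\|_{H^s}\le C(F,\|f\|_\infty)\|f\|_{H^s}.\tag{2.4}
$$
Applied to $f-\bar f$, the second one gives $E(F\circ f)\le C(F,\|f\|_\infty)E(f)$ for every smooth $F$.

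Fix $\delta\in(0,1)$ such that the nearest point projection $\Pi$ onto $N$ is smooth on the closed $2\delta$-neighborhood of $N$. Choose $G\in C_c^\infty(\mathbb R^L,\mathbb R^L)$ equal to $\Pi-\mathrm{id}$ there. On $N$ we have $G=0$ and $dG=\pi-I$. Taylor's formula for $G$ therefore gives a smooth $Q$ with
$$
(I-\pi(a))(b-a)=Q(a,b)[b-a,b-a]\qquad\text{for }a,b\in N.\tag{2.5}
$$

Let $\mathcal M$ be the group of orientation preserving Möbius transformations of $\mathbb S^n$. It acts transitively on the ball $\mathbb B^{n+1}$ by isometries of the hyperbolic distance $d_h$. We say that two sequences $\phi_k,\psi_k\in\mathcal M$ *diverge* from each other if $d_h(\phi_k(0),\psi_k(0))\to\infty$, where $0$ is the center of $\mathbb B^{n+1}$.

**Lemma 2.1.** *If $\phi_k$ diverges from the identity, then $\langle f\circ\phi_k,g\rangle\to0$ for all $f,g\in\mathcal H$.*

*Proof.* By invariance and density we may take $f$ and $g$ smooth. Every subsequence of $\phi_k$ has a further subsequence converging almost everywhere on $\mathbb S^n$ to a constant. Since $\int\mathcal Pg=0$, the claim follows from (2.1) and dominated convergence. ∎

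### 2.2 Homotopy Classes

For $u\in\mathcal H(N)$ define $U:\mathbb B^{n+1}\to\mathbb R^L$ by $U(\phi(0))=\overline{u\circ\phi}$ for $\phi\in\mathcal M$. This is the hyperbolic Poisson integral of $u$. It is continuous, and the extension of $u\circ\phi$ is $U\circ\phi$. Convergence of maps in $L^1$ implies locally uniform convergence of their extensions. By (2.2),
$$
\operatorname{dist}(U(\phi(0)),N)^2\le\frac1{|\mathbb S^n|}\int_{\mathbb S^n}\big|u\circ\phi-\overline{u\circ\phi}\big|^2\le\frac{E(u)}{n!\,|\mathbb S^n|}.\tag{2.6}
$$
By Lemma 2.1 and Rellich's theorem, the middle term tends to zero as $\phi(0)$ approaches the boundary. Thus
$$
Z(u)=\{a\in\mathbb B^{n+1}:\operatorname{dist}(U(a),N)\ge\delta\}
$$
is compact. We define $[u]$ as the class of $\Pi\circ U$ on any hyperbolic sphere enclosing $Z(u)$. As $N$ is simply connected, this is an element of $\pi_n(N)$. It is invariant under $\mathcal M$, and for continuous $u$ it is the usual class. This is a form of the construction of Brezis and Nirenberg [BN].

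Put $\varepsilon_0=n!\,|\mathbb S^n|\,\delta^2$. By (2.6), $E(u)<\varepsilon_0$ implies $Z(u)=\emptyset$. Hence
$$
E(u)\ge\varepsilon_0\qquad\text{whenever }[u]\ne0.\tag{2.7}
$$

## 3 Splitting of Bounded Sequences

**Lemma 3.1 (Splitting).** *Let $u_k\in\mathcal H(N)$ have bounded energy, and let $\phi_k^0,\dots,\phi_k^I\in\mathcal M$ be pairwise diverging. After passing to a subsequence, this family extends to a pairwise diverging family $\phi^0_k,\dots,\phi_k^J$ such that $u_k\circ\phi_k^j\rightharpoonup v_j\in\mathcal H(N)$, and*

1. *$\sum_{j=0}^JE(v_j)\le\lim_k E(u_k)$,*
2. *$E(v_j)\ge\varepsilon_0$ for $j>I$,*
3. *$[u_k]=\sum_{j=0}^J[v_j]$ for all large $k$.*

*Proof.* We may assume that $E(u_k)$ converges. Consider any finite pairwise diverging family. Along a subsequence, $u_k\circ\phi_k^j\to v_j$ weakly in $\mathcal H$, strongly in $L^2$ and almost everywhere. So $v_j\in\mathcal H(N)$. By invariance and Lemma 2.1,
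$$
0\le E\Big(u_k-\sum_jv_j\circ(\phi_k^j)^{-1}\Big)=E(u_k)-\sum_jE(v_j)+o(1).
$$
This gives the first assertion for every such family.

Suppose that, along a subsequence, there are points $a_k\in Z(u_k)$ whose distance from all the points $\phi_k^j(0)$ tends to infinity. Then we add to the family a sequence $\phi_k$ with $\phi_k(0)=a_k$. The new weak limit $v$ satisfies $\operatorname{dist}(\bar v,N)\ge\delta$, so $E(v)\ge\varepsilon_0$ by (2.6). By the first assertion, this procedure stops after finitely many steps.

When it stops, there is an $R$ such that for large $k$ the set $Z(u_k)$ lies in the union of the open hyperbolic balls of radius $R$ around the points $\phi_k^j(0)$. Enlarge $R$ so that the sphere $\Sigma$ of radius $R$ around $0$ encloses every $Z(v_j)$. For large $k$ the closed balls are disjoint.

The extensions satisfy $U_k\circ\phi_k^j\to V_j$ uniformly on $\Sigma$. So for large $k$, the map $\Pi\circ U_k$ has class $[v_j]$ on the boundary of the $j$-th ball. This map is continuous on the complement of the balls. Hence its class on a sphere enclosing all of them is $\sum_j[v_j]$. ∎

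**Corollary 3.2.** *If $u_k\to u$ strongly in $\mathcal H(N)$, then $[u_k]=[u]$ for large $k$.*

*Proof.* Apply Lemma 3.1 to an arbitrary subsequence, with $I=0$ and $\phi_k^0=\mathrm{id}$. The first two assertions force $J=0$. ∎

## 4 Euler–Lagrange Equations

We quote the following result.

**Theorem 4.1 (Hölder Regularity).** *If $u\in\mathcal H(N)$ is $\frac n2$-harmonic in an open set $D\subset\mathbb R^n$, then $u$ is locally Hölder continuous in $D$.*

For round spheres this is the main theorem of [S1], in the version for bounded maps noted in its introduction. For general $N$ it is proved in [GS] when $n$ is even, in [DL] when $n$ is odd and $D=\mathbb R^n$, and in [S2] when $n$ is odd and $D$ is arbitrary. The last case is needed only in Theorem 1.3.

The next proposition is proved in the appendix.

**Proposition 4.2 (Smoothness).** *The maps in Theorem 4.1 are smooth in $D$.*

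**Corollary 4.3.** *Let $D\subset\mathbb S^n$ be open. Suppose that $u\in\mathcal H(N)$ minimizes $E$ among the maps of class $[u]$ that agree with $u$ outside $D$. Then $u$ is $\frac n2$-harmonic and smooth in $D$, and $\pi(u)Pu=0$ pointwise in $D\cap\mathbb R^n$.*

*Proof.* Let $\varphi$ be as in Definition 1.1. By Taylor's formula and (2.4),
$$
\Pi(u+t\varphi)=u+t\,\pi(u)\varphi+O(t^2)\quad\text{in }\mathcal H .
$$
By Corollary 3.2 these maps are competitors for small $|t|$. So $u$ is $\frac n2$-harmonic in $D$. Now apply Proposition 4.2, using Möbius invariance at the point $\infty$. ∎

## 5 Interaction Estimates: Proof of Theorem 1.5

*Proof of Theorem 1.5.* Translate $N$ so that $u(0)=v(\infty)=0$. Choose $\chi\in C_c^\infty(B_\rho)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{\rho/2}$. Put $v_\varepsilon(x)=v(x/\varepsilon)$ and $d(x)=|x|+\varepsilon$. Since $v\circ\iota$ is smooth and vanishes at the origin, we have for every $j\ge0$
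$$
|\nabla^jv_\varepsilon|\lesssim\varepsilon\, d^{-1-j}\ \text{ in }\mathbb R^n,\qquad|\nabla^ju|\lesssim d^{1-j}\ \text{ in }B_\rho .\tag{5.1}
$$
Also $|u(x)|\lesssim|x|$ in all of $\mathbb R^n$. Distinguishing $|x|\le\sqrt\varepsilon$ from $|x|\ge\sqrt\varepsilon$, we see that $u+\chi v_\varepsilon$ lies within $C\sqrt\varepsilon$ of $N$. We define
$$
w_\varepsilon=\Pi(u+\chi v_\varepsilon)=u+v_\varepsilon+r_\varepsilon,\qquad r_\varepsilon=G(u+\chi v_\varepsilon)-(1-\chi)v_\varepsilon .
$$
This map is smooth in $B_\rho$, equals $u$ off $\operatorname{supp}\chi$, and satisfies $w_\varepsilon(0)=v(0)$.

*Step 1: the remainder.* We have $G(u)=G(v_\varepsilon)=G(0)=0$. So in $B_{\rho/2}$
$$
r_\varepsilon=\int_0^1\!\!\int_0^1D^2G(su+tv_\varepsilon)[u,v_\varepsilon]\,ds\,dt ,
$$
and (5.1) gives $|\nabla^jr_\varepsilon|\lesssim\varepsilon d^{-j}$ there.

Outside $B_{\rho/2}$, the function $G(u+\chi v_\varepsilon)=G(u+\chi v_\varepsilon)-G(u)$ vanishes off $\operatorname{supp}\chi$ and is $O(\varepsilon)$ together with all its derivatives. Altogether,
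$$
|\nabla^jr_\varepsilon|\lesssim\frac{\varepsilon\,d^{-j}}{1+|x|}\qquad\text{in }\mathbb R^n .
$$
Take a dyadic partition of unity $(\psi_i)_{i\ge0}$ with $d\approx2^i\varepsilon$ on $\operatorname{supp}\psi_i$. Rescaling to unit size shows that $E(\psi_ir_\varepsilon)^{1/2}\lesssim\varepsilon/(1+2^i\varepsilon)$. Summing over $i$, we find $r_\varepsilon\in\mathcal H$ and
$$
E(r_\varepsilon)\lesssim\varepsilon^2\log^2\varepsilon .\tag{5.2}
$$

*Step 2: the cross term.* By (2.1) we have $|Pv(y)|\lesssim(1+|y|)^{-2n}$. Dominated convergence gives
$$
\langle u,v_\varepsilon\rangle=\int Pv(y)\cdot u(\varepsilon y)\,dy=\varepsilon\int Pv(y)\cdot Ay\,dy+o(\varepsilon).
$$
Differentiate (2.3) for $f=v\circ\iota$ at the origin. Under $y=\iota(x)$, conformal invariance turns $P(v\circ\iota)(x)\,dx$ into $Pv(y)\,dy$. Hence the $i$-th column of $B$ equals
$$
\frac1{c_n}\int\frac{x_i}{|x|^2}\,P(v\circ\iota)(x)\,dx=\frac1{c_n}\int y_i\,Pv(y)\,dy .
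$$
It follows that
$$
\langle u,v_\varepsilon\rangle=c_n\operatorname{tr}(B^TA)\,\varepsilon+o(\varepsilon).\tag{5.3}
$$
In particular, (5.2) and (5.3) imply $E(w_\varepsilon)\to E(u)+E(v)$.

*Step 3: the homotopy class.* Almost everywhere we have $w_\varepsilon\to u$ and $w_\varepsilon(\varepsilon\,\cdot)\to v$. Along any sequence $\varepsilon_k\to0$, apply Lemma 3.1, starting with the identity and the dilations $x\mapsto\varepsilon_kx$. The limits $u$ and $v$ carry all the energy, so nothing is added to this family. Thus $[w_\varepsilon]=[u]+[v]$ for all small $\varepsilon$.

*Step 4: use of the equations.* Now let $u$ and $v$ be $\frac n2$-harmonic as in the statement. The difference $w_\varepsilon-u$ is supported in $\operatorname{supp}\chi$, where $Pu$ is bounded and normal to $N$ at $u$. Moreover $|w_\varepsilon-u|\lesssim|v_\varepsilon|$. By (2.5),
$$
|\langle u,w_\varepsilon-u\rangle|\lesssim\int_{B_\rho}|w_\varepsilon-u|^2\lesssim\varepsilon^2\int_{B_\rho}\frac{dx}{|x|^2}\lesssim\varepsilon^2 .
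$$
Likewise, $Pv_\varepsilon$ is normal to $N$ at $v_\varepsilon$. We have $|w_\varepsilon-v_\varepsilon|\lesssim|x|$: in $B_{\rho/2}$ because $\Pi$ is Lipschitz, and elsewhere because $N$ is bounded. So
$$
|\langle v_\varepsilon,w_\varepsilon-v_\varepsilon\rangle|\lesssim\int|Pv_\varepsilon|\,|x|^2\,dx=\varepsilon^2\int|Pv(y)|\,|y|^2\,dy\lesssim\varepsilon^2 .
$$
Both integrals converge because $n\ge3$.

Finally, expanding $w_\varepsilon=u+v_\varepsilon+r_\varepsilon$ gives the exact identity
$$
E(w_\varepsilon)=E(u)+E(v)-2\langle u,v_\varepsilon\rangle+2\langle u,w_\varepsilon-u\rangle+2\langle v_\varepsilon,w_\varepsilon-v_\varepsilon\rangle+E(r_\varepsilon).
$$
The last three terms are $o(\varepsilon)$, and (5.3) yields (1.1). ∎

**Corollary 5.1 (Binding).** *Let $u\in\mathcal H(N)$ be $\frac n2$-harmonic in an open set $D$, and let $v$ be $\frac n2$-harmonic in $\mathbb S^n$. If $u|_D$ and $v$ interact, then there is $w\in\mathcal H(N)$ with*
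$$
w=u\text{ outside }D,\qquad[w]=[u]+[v],\qquad E(w)<E(u)+E(v).
$$

*Proof.* Both maps are smooth by Proposition 4.2. Composing them with elements of $\mathcal M$, we may assume that they interact at $p=0$ and $q=\infty$. Then $M=B^TA\neq0$. Write
$$
M=R_1\operatorname{diag}(\sigma_1,\dots,\sigma_{n-1},\pm\sigma_n)R_2,\qquad R_1,R_2\in SO(n),
$$
where $\sigma_1\ge\dots\ge\sigma_n\ge0$ are the singular values of $M$. Replace $v$ by $v\circ R$ with $R=R_1R_2$. This preserves energy and class, and it replaces $B$ by $BR$. Since $n\ge3$,
$$
\operatorname{tr}\big((BR)^TA\big)=\sigma_1+\dots+\sigma_{n-1}\pm\sigma_n\ge\sigma_1>0 .
$$
Take $w=w_\varepsilon$ with $\varepsilon$ small in (1.1). ∎

**Corollary 5.2 (Gluing with a Neck).** *For $u,v\in C^\infty(\mathbb S^n,N)$ and $\eta>0$ there is a smooth map of class $[u]+[v]$ with energy less than $E(u)+E(v)+\eta$.*

*Proof.* Let $\gamma$ be a smooth path in $N$ from $u(0)$ to $v(\infty)$. Take $\psi\in C_c^\infty(\mathbb R^n,[0,1])$ with $\psi(0)=1$, and put $f(x)=J^{-1}\sum_{j=1}^J\psi(\Lambda^jx)$. By Lemma 2.1, $E(f)\to E(\psi)/J$ as $\Lambda\to\infty$. By (2.4), the null-homotopic map $\gamma\circ f$ therefore has arbitrarily small energy for suitable $J$ and $\Lambda$. It equals $u(0)$ at $\infty$ and $v(\infty)$ at $0$. Use the first part of Theorem 1.5 to glue $\gamma\circ f$ into $u$, and then to glue $v$ into the result. ∎

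## 6 Optimal Decompositions: Proof of Theorem 1.2

We begin with arbitrary $N$. Let $\bar e(\alpha)$ be the infimum of $\sum_jE(v_j)$ over all finite families in $\mathcal H(N)$ with $\sum_j[v_j]=\alpha$. A family attaining this infimum is called *optimal*.

**Lemma 6.1.** *Every $\alpha$ has an optimal family, and $\bar e(\alpha)=e(\alpha)$. The members of any optimal family are smooth minimizers of their classes, and no two of them interact.*

*Proof.* Take a minimizing sequence of families and discard the null-homotopic members. By (2.7) the number of remaining members is bounded, so we may assume that it is constant. Apply Lemma 3.1 to each of the finitely many sequences of members. The weak limits form a finite family whose classes add up to $\alpha$ and whose total energy is at most $\bar e(\alpha)$. This family is optimal.

A member of an optimal family minimizes $E$ in its class, since otherwise it could be replaced by a better map. By Corollary 4.3 it is smooth and $\frac n2$-harmonic. If two members interacted, Corollary 5.1 would replace them by one map and lower the total energy, which is impossible.

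Clearly $\bar e\le e$. Applying Corollary 5.2 repeatedly to an optimal family gives $e\le\bar e$. ∎

The function $\bar e$ is subadditive by definition, and null-homotopic members of an optimal family are constant. So Lemma 6.1 proves the first two assertions of Theorem 1.4.

The hypotheses on the target enter only through the next lemma.

**Lemma 6.2 (Existence of Interaction Points).** *Let $N$ satisfy (A) or (B). Let $u$ be a non-constant smooth map from a connected open subset of $\mathbb S^n$ into $N$, and let $v\in C^\infty(\mathbb S^n,N)$ with $[v]\ne0$. Then there is an isometry $T$ of $\mathbb R^L$ preserving $N$ such that $[T\circ v]=[v]$ and $u$ interacts with $T\circ v$.*

*Proof.* Assume (A). We take $T=\mathrm{id}$. The complement of a point in $N$ is contractible, so $v$ is surjective.

Since $du\neq0$ somewhere, there is a short curve $p(t)$, with $t$ in an open interval, such that $c(t)=u(p(t))$ is a regular embedded arc. On a tubular neighborhood of this arc in $\mathbb R^L$, let $F(y)$ be the parameter of the foot point of $y$. Then $F$ is smooth, and
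$$
F(c(t))=t,\qquad\nabla F(c(t))=c'(t)/|c'(t)|^2 .
$$
The function $F\circ v$ is smooth on an open subset of $\mathbb S^n$. By Sard's theorem it has a regular value $t$ in the interval. Choose $q$ with $v(q)=c(t)$. Then $d(F\circ v)_q\ne0$, which says that the image of $dv_q$ is not orthogonal to $c'(t)$. As $c'(t)$ lies in the image of $du_{p(t)}$, the two maps interact.

Assume (B). Choose $p$ and $q$ with $du_p\ne0$ and $dv_q\neq0$. By transitivity we may assume that $u(p)=v(q)=y$. The translates of the image of $dv_q$ under the stabilizer of $y$ span a nonzero invariant subspace of $T_yN$, and hence all of $T_yN$. So one of them is not orthogonal to the image of $du_p$. The group is connected, so its elements preserve homotopy classes. ∎

*Proof of Theorem 1.2.* Suppose that an optimal family had two members of nonzero class. By Lemma 6.2 we could move one of them, keeping its energy and its class, so that the two interact. This contradicts Lemma 6.1. Thus an optimal family for $\alpha\neq0$ consists of one smooth minimizer of class $\alpha$ and possibly some constants. The class $0$ is represented by constants. This proves the first assertion.

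For the second assertion, apply Lemma 6.2 and Corollary 5.1 to minimizers of $\alpha$ and $\beta$.

For the third, apply Lemma 3.1 to a minimizing sequence $u_k$. Because $e=\bar e$, the weak limits form an optimal family. So one of them, say $v_j$, has class $\alpha$ and energy $e(\alpha)$. The maps $u_k\circ\phi_k^j$ converge to $v_j$ weakly in $\mathcal H$, and their energies converge to $E(v_j)$. Hence they converge strongly. ∎

**Remark 6.3.** The energy of a map into a product $N_1\times N_2\subset\mathbb R^{L_1}\times\mathbb R^{L_2}$ is the sum of the energies of its components. So the existence of minimizers extends to products of targets of type (A) or (B). This includes every simply connected compact symmetric space, embedded equivariantly factor by factor.

## 7 The Dirichlet Problem: Proof of Theorem 1.3

Fix $\alpha$, and let $\mathcal A$ be the set of all $u\in\mathcal H(N)$ with $u=g$ almost everywhere outside $D$. Instead of prescribing the class, we minimize on all of $\mathcal A$ the functional
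$$
\mathcal F(u)=E(u)+e(\alpha-[u]).
$$

Let $u_k$ be a minimizing sequence. Its energy is bounded, since $\mathcal F(g)<\infty$. Apply Lemma 3.1 with $I=0$ and $\phi_k^0=\mathrm{id}$, and write $u=v_0$. Then $u\in\mathcal A$. For large $k$, subadditivity of $e$ gives
$$
e(\alpha-[u])\le e(\alpha-[u_k])+\sum_{j\ge1}E(v_j).
$$
Together with the first assertion of Lemma 3.1, this yields $\mathcal F(u)\le\lim\mathcal F(u_k)$. So $u$ minimizes $\mathcal F$.

In particular, $u$ minimizes $E$ among the maps in $\mathcal A$ of class $[u]$. By Corollary 4.3 it is smooth and $\frac n2$-harmonic in $D$. It has the same trace as $g$ on $\partial D$, so it is not constant in $D$.

Suppose that $\beta=\alpha-[u]\ne0$. By Theorem 1.2 the class $\beta$ contains a smooth minimizer $v$. By Lemma 6.2 we may assume that $u|_D$ and $v$ interact. Corollary 5.1 then gives $w\in\mathcal A$ with $[w]=\alpha$ and
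$$
\mathcal F(w)=E(w)<E(u)+e(\beta)=\mathcal F(u),
$$
a contradiction. Therefore $[u]=\alpha$.

On maps of class $\alpha$ we have $\mathcal F=E$, so $u$ is the required minimizer. Corollary 4.3 applies to every minimizer. ∎

## 8 Degree One and a Counterexample

The following lemma uses the normalization of J. Hersch [Her].

**Lemma 8.1.** *Let $y\mapsto y'\in\mathbb R^{n+1}$ be a coordinate projection with $|y'|\ge1$ on $N$. Let $u\in\mathcal H(N)$, and suppose that $y\mapsto y'/|y'|$ sends $[u]$ to a class of nonzero degree. Then $E(u')\ge n!\,|\mathbb S^n|$. Equality holds only if $u'$ is a conformal diffeomorphism onto the unit sphere.*

*Proof.* On a large hyperbolic sphere we have $|U-\Pi\circ U|<1$. There $U'$ is homotopic to $(\Pi\circ U)'$ in $\mathbb R^{n+1}\setminus\{0\}$, so it has nonzero degree. Hence $U'$ has a zero. After a Möbius transformation, $u'$ has mean zero, and (2.2) gives
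$$
E(u')\ge n!\int_{\mathbb S^n}|u'|^2\ge n!\,|\mathbb S^n| .
$$
In case of equality $u'$ is linear and $|u'|=1$, so $u'$ is an orthogonal map. ∎

The identity of $\mathbb S^n$ has energy $n!\,|\mathbb S^n|$. Lemma 8.1 and the second assertion of Theorem 1.2 therefore give the following.

**Corollary 8.2.** *For the round target $\mathbb S^n$, $n\geq3$, the minimizers of degree $\pm1$ are the conformal diffeomorphisms, and*
$$
e(\pm1)=n!\,|\mathbb S^n|,\qquad e(d)<|d|\;n!\,|\mathbb S^n|\quad\text{for }|d|\ge2 .
$$
*Since $e(2d)<2e(d)$ for $d\neq0$, no map of nonzero degree attains the best constant $c$ in the inequality $c\,|\deg u|\le E(u)$.*

*Proof of the third assertion of Theorem 1.4.* Write the points of $\mathbb R^{2n+2}$ as $(y',y'')$ with $y',y''\in\mathbb R^{n+1}$, and fix a unit vector $\nu\in\mathbb R^{n+1}$. The hypersurfaces
$$
N_1=\{(|y'|-2)^2+|y''-5\nu|^2=1\},\qquad N_2=\{|y'-5\nu|^2+(|y''|-2)^2=1\}
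$$
are disjoint copies of $\mathbb S^n\times\mathbb S^{n+1}$. Let $N$ be their connected sum along a thin tube around the segment from $(3\nu,5\nu)$ to $(5\nu,3\nu)$. Then $N$ is simply connected. On $N$ we have $|y'|\ge1$ and $|y''|\ge1$, and equality never holds in both at once.

The maps $x\mapsto(x,5\nu)$ and $x\mapsto(5\nu,x)$ send $\mathbb S^n$ into $N$, and each has energy $n!\,|\mathbb S^n|$. Let $\alpha$ be the sum of their classes. By subadditivity, $e(\alpha)\le2\,n!\,|\mathbb S^n|$.

If $[u]=\alpha$, then Lemma 8.1 applies to both $u'$ and $u''$, and equality cannot hold for both. Hence
$$
E(u)=E(u')+E(u'')>2\,n!\,|\mathbb S^n|\ge e(\alpha).
$$
So $\alpha$ contains no minimizer. ∎

## A Ingredients for Higher Regularity

*Proof of Proposition 4.2.* After shrinking $D$ we may assume that $u\in C^{0,\gamma}(D)$ for some $\gamma\in(0,1)$.

*Localization.* Fix $x_0\in D$, and translate $N$ so that $u(x_0)=0$. Choose $\eta\in C_c^\infty(D,[0,1])$, equal to $1$ on a ball $\Omega$ around $x_0$, such that $|u|<\delta$ on $\operatorname{supp}\eta$. The map $\tilde u=\Pi(\eta u)$ is $N$-valued, has compact support, and belongs to $H^{n/2}\cap C^{0,\gamma}(\mathbb R^n)$. It belongs to $H^s(\mathbb R^n)$ whenever $u\in H^s_{\rm loc}(D)$.

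Since $\tilde u=u$ in $\Omega$, the distribution $f=P(\tilde u-u)$ is smooth there. Writing again $u$ for $\tilde u$, we have
$$
\langle u,\pi(u)\varphi\rangle=\int f\cdot\pi(u)\varphi\tag{A.1}
$$
for all $\varphi\in H^{n/2}\cap L^\infty$ with compact support in $\Omega$. Fix $\zeta\in C_c^\infty(\Omega)$.

*Step 1: $u\in H^s_{\rm loc}(D)$ for some $s>\frac n2$.* For small $h\in\mathbb R^n$ put $u_h=u(\cdot+h)$ and $w=u_h-u$. Then
$$
\|w\|_\infty\lesssim|h|^\gamma,\qquad\|w\|_{H^{n/2}}\lesssim1,\qquad\|w\|_{H^{n/2-1}}\lesssim|h| .
$$
By (2.5) and (2.4),
$$
\|\zeta^2(I-\pi(u))w\|_{H^{n/2}}\lesssim\|w\|_\infty\|w\|_{H^{n/2}}+\|w\|_\infty^2\lesssim|h|^\gamma .
$$
Using (A.1) for the tangential part of $\zeta^2w$, we obtain $|\langle u,\zeta^2w\rangle|\lesssim|h|^\gamma$. The same argument applies to $u_h$. Subtracting gives $|\langle w,\zeta^2w\rangle|\lesssim|h|^\gamma$.

The commutator $[P,\zeta]$ maps $H^{n/2-1}$ boundedly into $H^{-n/2}$. This follows from the inequality $\big||\xi|^n-|\theta|^n\big|\lesssim|\xi-\theta|(|\xi|+|\theta|)^{n-1}$ and the rapid decay of $\hat\zeta$. Therefore
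$$
E(\zeta w)=\langle w,\zeta^2w\rangle+O(|h|)\lesssim|h|^\gamma .
$$
It follows that $\|(\zeta u)(\cdot+h)-\zeta u\|_{H^{n/2}}\lesssim|h|^{\gamma/2}$. Hence $\zeta u\in H^s$ for every $s<\frac n2+\frac\gamma2$.

*Step 2: if $u\in H^s_{\rm loc}(D)$ with $s>\frac n2$, then $u\in H^{s+\kappa}_{\rm loc}(D)$, where $\kappa=\frac12\min\{1,s-\frac n2\}$.* We estimate a bilinear Fourier symbol pointwise, in the spirit of the compensation estimates of [S1].

Let $b=\zeta\pi(u)\in H^s$. Since $u$ takes values in $N$, we have $b\,\partial_iu=\zeta\partial_iu$. By (A.1), we have $b\,Pu=bf$. Thus
$$
P(\zeta\partial_iu)-\partial_i(bf)=P(b\,\partial_iu)-\partial_i(b\,Pu).\tag{A.2}
$$
Up to a constant factor, the Fourier transform of the right-hand side is
$$
\int m(\xi,\theta)\,\hat b(\xi-\theta)\,\hat u(\theta)\,d\theta,\qquad m(\xi,\theta)=|\xi|^n\theta_i-\xi_i|\theta|^n .
$$
Note that $m(\xi,\xi)=0$. Consequently,
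$$
|m|\lesssim\begin{cases}|\xi|^n|\xi-\theta|&\text{if }|\xi-\theta|\le|\xi|/2,\\ |\xi|^n|\theta|&\text{if }|\theta|\le|\xi|/2,\\ |\xi|\,|\theta|^n&\text{otherwise.}\end{cases}
$$
In the last case $|\theta|\approx|\xi-\theta|\gtrsim|\xi|$. The three cases together give
$$
|\xi|^{s+\kappa-n-1}|m|\lesssim|\xi-\theta|^\kappa|\theta|^s+|\xi-\theta|^s|\theta|^\kappa+|\xi|^{\kappa-s}|\xi-\theta|^s|\theta|^s .
$$

Because $\kappa<s-\frac n2$, the functions $|\cdot|^\kappa\hat b$ and $|\cdot|^\kappa\hat u$ lie in $L^1$, and $|\xi|^{\kappa-s}$ is square integrable on $\{|\xi|\ge1\}$. Apply Young's inequality to the first two terms and the Cauchy–Schwarz inequality to the third. This shows that the Fourier transform of (A.2), multiplied by $|\xi|^{s+\kappa-n-1}$, is square integrable on $\{|\xi|\ge1\}$.

The same is true for $\partial_i(bf)\in H^{s-1}$, and hence for $P(\zeta\partial_iu)$. Since $\zeta\partial_iu\in L^2$, we conclude that $\zeta\partial_iu\in H^{s+\kappa-1}$.

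Iterating Step 2 gives $u\in H^s_{\rm loc}(D)$ for every $s$. ∎
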